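\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}

\title{\textbf{H\"older homeomorphisms onto Heisenberg groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve Gromov's H\"older equivalence problem for the first Heisenberg group. For every $\alpha<2/3$ there is a locally $\alpha$-H\"older homeomorphism from $\R^3$ onto $\HH^1$ with its Carnot--Carath\'eodory metric. This matches Gromov's upper bound, and disproves the conjecture that the best exponent is $1/2$. For $\HH^n$ we reach every exponent below $\max\{2/3,\,1-1/n\}$, while the upper bound is $1-1/(n+2)$. The homeomorphisms are $C^0$-limits of diffeomorphisms which push the vertical lines towards isotropic curves at smaller and smaller scales.
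\end{abstract}

\tableofcontents

\section{Introduction}

The Heisenberg group $\HH^n$ is the space $\R^{2n+1}$ with the contact structure $\xi=\ker\theta$, where $\theta=dz-\sum_i y_idx_i$, and with the Carnot--Carath\'eodory distance $d$. By the ball-box theorem, the identity map from Euclidean space to $\HH^n$ is locally $\frac12$-H\"older. It is no better, because of the vertical lines, which are the orbits of $Z=\partial/\partial z$. Gromov's \emph{H\"older equivalence problem} \cite{Gr} asks for the value of the following number.

\begin{defn}
Let $\alpha(\HH^n)$ be the supremum of those $\alpha$ for which some nonempty open subset of Euclidean $\R^{2n+1}$ admits an $\alpha$-H\"older homeomorphism onto an open subset of $(\HH^n,d)$.
\end{defn}

Gromov proved that an open subset of $\R^{n+1}$ has no $\alpha$-H\"older embedding in $\HH^n$ when $\alpha>\frac{n+1}{n+2}$. Hence
\begin{equation}\label{eq:gromov}
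\frac12\leq\alpha(\HH^n)\leq\frac{n+1}{n+2}.
\end{equation}
The conjecture that goes by his name says that $\alpha(\HH^n)=\frac12$, and in a stronger form that such embeddings do not exist for any $\alpha>\frac12$. It has been confirmed under additional regularity assumptions \cite{LZ,BHW,HMS}. Z\"ust \cite{Zu} showed that for $\alpha>\frac23$ every $\alpha$-H\"older map from a disc to $\HH^1$ factors through a tree. The closest result in the other direction is due to Wenger and Young \cite{WY}, who constructed proper maps $\R^3\to\HH^1$ of degree one with exponents arbitrarily close to $\frac23$. Their construction does not give injectivity. As far as we know, neither bound in \eqref{eq:gromov} had been improved for any $n$.\\

Our approach comes from $C^0$ contact geometry. Stoki\'c \cite{St} established a quantitative $h$-principle for subcritical isotropic embeddings, following the symplectic one of Buhovsky and Opshtein \cite{BO}, and constructed a contact homeomorphism which carries an isotropic curve to a transverse one. He replaces the transverse curve by thin isotropic spirals, stretches neighbourhoods by contact flows, and composes infinitely many such moves at decreasing scales. We apply this scheme to all the vertical lines at once. The basic move is the following, where norms refer to a left-invariant Riemannian metric.

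\begin{thm}[Making the vertical lines isotropic]\label{thm:vertical}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $n\geq2$. There is a diffeomorphism $\Psi$ of $\HH^n$, at bounded distance from the identity, such that $D\Psi$ and $D\Psi^{-1}$ are bounded and $\theta(D\Psi\,Z)=0$.
\item Let $n=1$ and $0<\varepsilon<1$. There is a constant $C$, and for every $r\geq1$ a diffeomorphism $\Psi_r$ of $\HH^1$ at bounded distance from the identity, such that
\[
|\theta(D\Psi_r\,Z)|\leq C/r,\qquad \|D\Psi_r\|\leq Cr^{\varepsilon},\qquad \|D\Psi_r^{-1}\|\leq Cr^{1+\varepsilon}.
\]
\end{enumerate}
\end{thm}

\noindent Part (a) is proved with spirals, as a case of an $h$-principle for frames (Section \ref{sec:frames}). In dimension three, where curves are not subcritical, we make the lines Legendrian near a graph and squeeze the rest of the space by a contactomorphism (Section \ref{sec:three}). Repeating these moves at all scales gives our main results.

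\begin{thm}\label{thm:H1}
For every $\alpha<\frac23$ there is a locally $\alpha$-H\"older homeomorphism $\R^3\to(\HH^1,d)$. Consequently $\alpha(\HH^1)=\frac23$.
\end{thm}

\begin{thm}\label{thm:Hn}
Let $n\geq2$. For every $\alpha<\max\{\frac23,\frac{n-1}{n}\}$ there is a locally $\alpha$-H\"older homeomorphism $\R^{2n+1}\to(\HH^n,d)$.
\end{thm}

Restricting to affine subspaces, we obtain the following.

\begin{cor}
For every $n\geq1$ and $\alpha<\frac23$ there is a locally $\alpha$-H\"older embedding $\R^{n+1}\to\HH^n$. Thus both forms of Gromov's conjecture fail for every $n$.
\end{cor}

\begin{rem}
For $n\geq3$ we now have $\frac1{n+2}\leq 1-\alpha(\HH^n)\leq\frac1n$, so the upper bound in \eqref{eq:gromov} is asymptotically sharp. We do not determine $\alpha(\HH^n)$ exactly for $n\geq2$, and we do not know whether the exponent $\frac23$ is attained in $\HH^1$.
\end{rem}

Besides \cite{St}, we borrow Shub's conjugacy argument for expanding maps \cite{Sh}, Nash's twists \cite{Na}, and Giroux's description of contact structures by open books \cite{Gi}. A self-similar construction based on the Heisenberg dilations is also the starting point of \cite{WY}.

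\section{Preliminaries}

\subsection{Heisenberg groups and bounded diffeomorphisms}

We write points of $\HH^n$ as $(x,y,z)\in\R^n\times\R^n\times\R$, with the product
\[
(x,y,z)\cdot(v,u,\zeta)=(x+v,\ y+u,\ z+\zeta+y\cdot v).
\]
The coframe $dx_i,dy_i,\theta$ is left-invariant, and its dual frame is $X_i=\partial_{x_i}+y_i\partial_z$, $Y_i=\partial_{y_i}$, $Z$. We declare it orthonormal, and denote the resulting norm by $|\cdot|$ and the Riemannian distance by $\rho$. A tangent vector splits as $w=w_h+\theta(w)Z$, and it is \emph{horizontal} if $\theta(w)=0$. The distance $d$ is the infimum of lengths of horizontal curves. Both $d$ and $\rho$ are proper and left-invariant, and they induce the usual topology, so a bound on one of them gives a bound on the other.

The dilation $\delta_r(x,y,z)=(rx,ry,r^2z)$ multiplies $d$ and $w_h$ by $r$, and $\theta(w)$ by $r^2$. The quotient $N=\Z^{2n+1}\backslash\HH^n$ is a circle bundle over $T^{2n}$, with fibres tangent to $Z$ and connection form $\theta$.\\

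A smooth function is called \emph{bounded} if it is bounded together with all its iterated derivatives along the frame. By its \emph{bounds} we mean the sequence of these sup norms. The same words apply to vector fields and forms, through their coefficients in the frame.

Given bounded functions $v,u:\HH^n\to\R^n$ and $\zeta:\HH^n\to\R$, put $\Psi(g)=g\cdot(v(g),u(g),\zeta(g))$. Then
\begin{equation}\label{eq:pullback}
\Psi^*dx=dx+dv,\quad \Psi^*dy=dy+du,\quad \Psi^*\theta=\theta+d\zeta+v\cdot dy-u\cdot(dx+dv).
\end{equation}
Suppose that the determinant of $D\Psi$ in our frame is bounded away from zero. Then $\Psi$ is a local diffeomorphism at bounded distance from the identity. It is therefore a covering, and hence a diffeomorphism. We call such a map a \emph{bounded diffeomorphism}. By the chain rule, these maps form a group which preserves bounded functions, fields and forms, and all new bounds depend only on the old ones and on the lower bound for the determinant.

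\subsection{H\"older homeomorphisms as $C^0$-limits}

The next lemma turns a single diffeomorphism into an infinite composition. It is Shub's argument \cite{Sh}, with the source and the target measured in different metrics.

\begin{lemma}\label{lem:limit}
Let $R>1$, and let $T$ be a diffeomorphism of $\HH^n$ such that
\begin{enumerate}
\item $\sup_g d(Tg,\delta_Rg)<\infty$,
\item $|DT\,w|\geq2|w|$ for all $w$,
\item $\|DT\,w\|\leq L\|w\|$ for all $w$, where $\|\cdot\|$ is some left-invariant norm.
\end{enumerate}
Then $\delta_R^{-k}\circ T^k$ converges uniformly to a homeomorphism $F:\R^{2n+1}\to(\HH^n,d)$ which is locally $\alpha$-H\"older, with $\alpha=\log R/\log L$.
\end{lemma}

\begin{proof}
By 1., the $d$-distance between $\delta_R^{-k}T^k$ and $\delta_R^{-k-1}T^{k+1}$ is $O(R^{-k})$. So the limit $F$ exists and is continuous. It satisfies $F\circ T=\delta_R\circ F$, and $d(Fg,g)\leq C_1$ for some constant $C_1$.

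If $Fg=Fg'$, then $FT^kg=FT^kg'$, and so $d(T^kg,T^kg')\leq2C_1$ for all $k\geq0$. But 2. shows that $T^{-1}$ is $\frac12$-Lipschitz for $\rho$, hence $g=g'$. Thus $F$ is injective and proper. By invariance of domain it is a homeomorphism.

Let $\rho'$ be the length metric of $\|\cdot\|$. It is locally bi-Lipschitz to the Euclidean metric. Suppose that $L^{-k-1}<\rho'(g,g')\leq L^{-k}$ with $k\geq0$. Then $\rho'(T^kg,T^kg')\leq1$, so $d(T^kg,T^kg')$ is at most a constant $C_2$. Therefore
\[
d(Fg,Fg')=R^{-k}d(FT^kg,FT^kg')\leq(2C_1+C_2)R^{-k}\leq(2C_1+C_2)R\,\rho'(g,g')^{\alpha}.\qedhere
\]
\end{proof}

For $T=\delta_R$ the best constant is $L=R^2$, attained on $Z$, and we recover the exponent $\frac12$. Our task is to lower $L$.

\subsection{Directed embeddings}

In dimension three we use the following case of Gromov's $h$-principle.

\begin{thm}[{\cite[Theorem 4.5.1]{EM}}]\label{thm:directed}
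Let $S$ be an open surface embedded in a manifold $W$, and let $\mathcal A$ be an open subset of the bundle of tangent $2$-planes of $W$. Suppose that the field $TS$ is homotopic, through fields of planes along $S$, to a field with values in $\mathcal A$. Then $S$ is isotopic to an embedded surface whose tangent planes lie in $\mathcal A$.
\end{thm}

\section{Quantitative $h$-principle for horizontal frames}\label{sec:frames}

Fix functions $\varphi_1,\varphi_2:N\to\R$ such that $(Z\varphi_1,Z\varphi_2)$ never vanishes. They are constructed in the appendix. Lift them to $\HH^n$, and for $K\geq1$ put $\varphi_i^K=K^{-2}\varphi_i\circ\delta_K$. Then $\varphi_i^K=O(K^{-2})$, its horizontal derivatives are $O(K^{-1})$, and the length of $(Z\varphi_1^K,Z\varphi_2^K)$ lies between two positive constants independent of $K$. In each step below, $K$ is a new large number which depends only on the bounds of the data of that step.

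\subsection{The case $n\geq3$}

Write $x=(x',x_n)$ with $x'\in\R^{n-1}$, and similarly $u=(u',u_n)$.

\begin{defn}
Bounded vector fields $V_1,\ldots,V_k$ form a \emph{graphical frame} if there is a bounded function $A:\HH^n\to GL_{n-1}(\R)$, with bounded inverse, whose first $k$ columns are $dx'(V_1),\ldots,dx'(V_k)$. The bounds of the frame include those of $A$ and $A^{-1}$. We allow $k=0$, with $A=I$.
\end{defn}

\begin{prop}\label{prop:frames}
Let $1\leq k\leq n-2$, and let $V_1,\ldots,V_{k-1}$ be a horizontal graphical frame. There is a bounded diffeomorphism $\Psi$ which takes $V_1,\ldots,V_{k-1},Z$ to a horizontal graphical frame. The bounds of $\Psi^{\pm1}$ and of the new frame depend only on those of the given frame.
\end{prop}

\begin{proof}
\textbf{Step I (tilting the vertical direction).} Denote the columns of $A$ by $A_j$. Since $k+1\leq n-1$, we can put
\[
v=(\varphi_1^KA_k+\varphi_2^KA_{k+1},\,0),\qquad u=0,\qquad\zeta=0.
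\]
Let $\Psi$ be the corresponding map, and let $b=Z\varphi_1^K$, $c=Z\varphi_2^K$. By \eqref{eq:pullback}, up to an error $O(K^{-1})$, the matrix of $D\Psi$ fixes horizontal vectors and adds a bounded horizontal vector to $Z$. So $\Psi$ is a bounded diffeomorphism for large $K$. Moreover,
\[
dx'(D\Psi\,V_j)=A_j+O(K^{-1}),\qquad dx'(D\Psi\,Z)=bA_k+cA_{k+1}+O(K^{-2}).
\]
Complete these $k$ columns by $-cA_k+bA_{k+1}$ and by the $A_j$ with $j>k+1$. The determinant of the resulting matrix is $(b^2+c^2)\det A+O(K^{-1})$. Hence the image of $V_1,\ldots,V_{k-1},Z$ is a graphical frame. We rename it $V_1,\ldots,V_k$, with matrix $A$.\\

\textbf{Step II (adding spirals).} For a $1$-form $\beta$ define
\[
B(\beta)=(A^{-1})^{T}\big(\beta(V_1),\ldots,\beta(V_k),0,\ldots,0\big)\in\R^{n-1},
\]
so that $\beta$ and $B(\beta)\cdot dx'$ agree on the frame. In particular, on the frame we have $\theta=\sum_{i<n}h_i\,dx_i$ with bounded functions $h_i$.

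We remove one term $h\,dx_i$ of this sum. Put
\[
v=\big(0,\,K^{-1/2}\sin Kx_i\big),\qquad u_n=2K^{-1/2}h\cos Kx_i,\qquad \zeta=(2K)^{-1}h\sin2Kx_i,
\]
and leave $u'$ to be chosen. Since $u_n\,dv_n=h(1+\cos2Kx_i)\,dx_i$, formula \eqref{eq:pullback} gives
\[
\Psi^*\theta=\theta-h\,dx_i+\beta-u'\cdot dx',\qquad \beta=(2K)^{-1}\sin(2Kx_i)\,dh+v_n\,dy_n-u_n\,dx_n .
\]
Choose $u'=B(\beta)$. Then $\Psi^*\theta=\theta-h\,dx_i$ exactly on the frame.

Let us check that $\Psi$ is a bounded diffeomorphism. It preserves $x'$, so its determinant is that of its restriction to $\ker dx'$. Vectors in $\ker dx'$ annihilate the phase $Kx_i$. Hence $v,u,\zeta$ and their derivatives along $\ker dx'$ are all $O(K^{-1/2})$. By \eqref{eq:pullback}, the determinant is $1+O(K^{-1/2})$.

Since $\Psi$ preserves $x'$, the frame $\Psi_*V_j$ is graphical, with matrix $A\circ\Psi^{-1}$. On this frame $\theta=\sum_{l\neq i}(h_l\circ\Psi^{-1})\,dx_l$. After $n-1$ such moves the frame is horizontal.
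\end{proof}

The case $k=1$ is Theorem \ref{thm:vertical} (a) for $n\geq3$.

\subsection{The case $n=2$}

Here we tilt $Z$ into the $(x_1,y_1)$-plane, and use both $x_1$ and $y_1$ as phases. Components of $v,u,\zeta$ which are not mentioned are zero.

First take $v_1=\varphi_1^K$ and $u_1=\varphi_2^K$. As in Step I, this defines a bounded diffeomorphism for large $K$. The image $V$ of $Z$ satisfies $Vx_2=Vy_2=0$ and $|Vx_1|+|Vy_1|\geq8c$ for some $c>0$. Using a partition of unity in the variables $Vx_1$ and $Vy_1$, write
\[
\theta(V)=h\,Vx_1+\tilde h\,Vy_1,
\]
where $h,\tilde h$ are bounded, $h=0$ where $|Vx_1|\leq2c$, and $\tilde h=0$ where $|Vy_1|\leq2c$.\\

Next let $q=Vh/Vx_1$, extended by zero, and put
\begin{align*}
v_2&=K^{-1/2}\sin Kx_1,& \zeta&=(2K)^{-1}h\sin2Kx_1+(2K)^{-2}q\cos2Kx_1,\\
u_2&=2K^{-1/2}h\cos Kx_1,& u_1&=(2K)^{-2}\,(Vq/Vx_1)\cos2Kx_1 .
\end{align*}
Then $V\zeta=h\cos(2Kx_1)Vx_1+u_1Vx_1$, so \eqref{eq:pullback} gives $\theta(D\Psi\,V)=\tilde h\,Vy_1$. The map $\Psi$ preserves $x_1$, and it is a bounded diffeomorphism for the same reason as in Step II. We also have $dy_1(D\Psi\,V)=Vy_1+O(K^{-1})$. So for large $K$ the field $V'=\Psi_*V$ satisfies $\theta(V')=h'\,V'y_1$, where $h'$ is bounded and vanishes where $|V'y_1|\leq c$.\\

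Finally, let $\chi$ be a smooth function of $V'y_1$ which is $1$ where $|V'y_1|\geq c$ and $0$ where $|V'y_1|\leq c/2$. Put
\[
v_2=K^{-1/2}\chi\sin Ky_1,\qquad u_2=2K^{-1/2}h'\cos Ky_1,\qquad\zeta=(2K)^{-1}h'\sin2Ky_1,
\]
and leave $v_1$ to be chosen. Since $h'\chi=h'$ and $h'd\chi=0$, we get
\[
\Psi^*\theta=\theta-h'dy_1+\beta+v_1dy_1,\qquad\beta=(2K)^{-1}\sin(2Ky_1)\,dh'+v_2dy_2-u_2dx_2 .
\]
The form $\beta$ vanishes where $|V'y_1|\leq c/2$, so we may take $v_1=-\beta(V')/V'y_1$. Then $\theta(D\Psi\,V')=0$. This map preserves $y_1$, and $v,u,\zeta$ and their derivatives along $\ker dy_1$ are $O(K^{-1/2})$. Hence it is a bounded diffeomorphism. The composition of the three maps proves Theorem \ref{thm:vertical} (a) for $n=2$. \qed

\section{Taking the vertical foliation to an almost Legendrian one}\label{sec:three}

We prove Theorem \ref{thm:vertical} (b). Let $n=1$ and fix $\varepsilon$. We work on the compact manifold $N$. A diffeomorphism of $N$ isotopic to the identity has a lift to $\HH^1$ which commutes with the lattice, and such a lift is at bounded distance from the identity.

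\subsection{An open book with slow expansion}

Choose a smooth function $a:\R/\Z\to\R$ with $a(x)=x/2$ near $0$ and $-\varepsilon/4\leq a'\leq1/2$. Let $G=\{x=0\}\cup\{y=0\}\subset\R^2/\Z^2$. Near $G$ define a vector field $\nu$ by
\[
\nu=a(x)\partial_x+(1-a'(x))\,y\,\partial_y\ \text{ near }\{y=0\},\qquad
\nu=(1-a'(y))\,x\,\partial_x+a(y)\partial_y\ \text{ near }\{x=0\}.
\]
Near the origin both formulas give $\frac12(x\partial_x+y\partial_y)$. The divergence of $\nu$ is $1$. Let $\psi_s$ be the flow of $-\nu$.

Let $\Sigma_0$ be the union of two thin strips around the two circles, with corners rounded. It is a torus with one disc removed. The field $\nu$ points outwards along $\partial\Sigma_0$, and $\psi_s(\Sigma_0)$ shrinks to $G$ as $s\to\infty$. Along $G$ the matrix $-D\nu$ is diagonal, with entries $-a'$ and $a'-1$. So if the strips are thin enough, the symmetric part of $-D\nu$ is at most $\varepsilon/2$ on $\Sigma_0$. Together with $\det D\psi_s=e^{-s}$, this gives
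\begin{equation}\label{eq:slow}
\|D\psi_s\|\leq e^{\varepsilon s/2},\qquad\|(D\psi_s)^{-1}\|\leq e^{(1+\varepsilon/2)s}\qquad\text{on }\Sigma_0,\quad s\geq0.
\end{equation}

Let $\lambda=\kappa\,\iota_\nu(dx\wedge dy)$, where $\kappa>0$ is chosen so that $\int_{\Sigma_0}d\lambda=\frac12$. In a collar of $\partial\Sigma_0=\{\sigma=\frac12\}$ there are coordinates $\sigma$ and $\vartheta\in\R/\Z$ with $\lambda=\sigma\,d\vartheta$ and $\nu=\sigma\partial_\sigma$. Extend the collar over $\frac12\leq\sigma<1$ by the same formulas, and call the resulting open surface $\Sigma$.

\begin{lemma}\label{lem:book}
The complement of a circle in $N$ can be identified with $\Sigma\times\R/\Z$ in such a way that $\theta'=dt+\lambda$ extends to a contact form on $N$ defining $\xi$. The closure $P$ of $\Sigma\times\{\frac12\}$ is a smooth compact surface bounded by this circle, and $\xi$ is transverse to $\partial P$.
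\end{lemma}

\begin{proof}
On the end of $\Sigma\times\R/\Z$ put $\sigma=1-\varrho^2$ and $t'=t+\vartheta$. Then $\theta'=dt'-\varrho^2d\vartheta$. Regarding $(\varrho,\vartheta)$ as polar coordinates on a disc, add the circle $\varrho=0$. We obtain a principal circle bundle over a torus, with a connection form $\theta'$ whose curvature is an area form of total area $1$. The surface $P$ is given near $\varrho=0$ by $t'=\vartheta+\frac12$, so it has the stated properties.

The form $\theta$ on $N$ is also a connection whose curvature is an area form of total area $1$. Thus the two bundles are isomorphic, by a map which respects the orientations given by the curvatures. Convex combinations of the two connections are then contact forms, and Gray's theorem \cite[Theorem 2.2.2]{Ge} identifies their kernels.
\end{proof}

The field $Z$ need not be related to the coordinate $t$, and we will not use any such relation.

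\subsection{Squeezing the complement of a page}

Identify $N\setminus P$ with $\Sigma\times(-\frac12,\frac12)$. On this set the contact Hamiltonian $-t$ generates, for $s\geq0$, the maps
\[
c_s(w,t)=(\psi_s(w),e^{-s}t),\qquad c_s^*\theta'=e^{-s}\theta'.
\]
A single cut-off of this flow would have a large derivative in the cut-off region. We avoid this by spreading the cut-off over many nested collars.

\begin{lemma}\label{lem:squeeze}
There are a compact set $Q\subset N\setminus P$, a constant $C$, and contactomorphisms $\chi_s$ of $N$ for $s\geq0$, isotopic to the identity, such that
\begin{enumerate}
\item every compact subset of $N\setminus P$ can be moved into $Q$ by a contact isotopy of $N$,
\item $\chi_s^*\theta'=e^{-s}\theta'$ on $Q$,
\item $\|D\chi_s\|\leq Ce^{\varepsilon s}$ and $\|D\chi_s^{-1}\|\leq Ce^{(1+\varepsilon)s}$ on all of $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
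Let $Q_0=\Sigma_0\times[-\frac14,\frac14]$ and $Q_j=c_j(Q_0)$. These sets are forward invariant under $c_s$, and $Q_{j+1}\subset\operatorname{int}Q_j$. Multiply the Hamiltonian $-t$ by a function which is supported in $\operatorname{int}Q_0$ and equals $1$ near $Q_1$. Its flow $b_s$ agrees with $c_s$ on $Q_1$ for $s\geq0$. By compactness, $\|Db_s^{\pm1}\|\leq e^{C_0s}$ for some $C_0$.

Fix an integer $M\geq2C_0/\varepsilon$ and let $Q=Q_M$. Every compact subset of $N\setminus P$ enters $Q$ under the flow $c_s$. Cutting off the Hamiltonian away from the track of this subset proves 1.

For $0\leq j<M$ let $b^j_s=c_j\circ b_s\circ c_j^{-1}$ on $Q_j$, extended by the identity. This flow is supported in $\operatorname{int}Q_j$ and agrees with $c_s$ on $Q_{j+1}$. It satisfies $\|(Db^j_s)^{\pm1}\|\leq C'e^{C_0s}$, where $C'$ depends on $M$ but $C_0$ does not. Define
\[
\chi_s=b^0_{s/M}\circ b^1_{s/M}\circ\cdots\circ b^{M-1}_{s/M}.
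\]
On $Q$ we have $\chi_s=c_s$, which proves 2. Outside $Q_0$ it is the identity.

Consider a point of $Q_j\setminus Q_{j+1}$ with $j<M$. The factors with index greater than $j$ fix it. The factor $b^j_{s/M}$ keeps it in $Q_j$, where each of the remaining $j$ factors acts as $c_{s/M}$. Hence
\[
\chi_s=c_{js/M}\circ b^j_{s/M}\quad\text{on }Q_j\setminus Q_{j+1}.
\]
Since $C_0s/M\leq\varepsilon s/2$, the estimates in 3. follow from \eqref{eq:slow}.
\end{proof}

\subsection{Making the fibres Legendrian near a page}

\begin{lemma}\label{lem:legendrian}
There is a diffeomorphism $\Phi$ of $N$, isotopic to the identity, such that $\Phi_*Z$ is tangent to $\xi$ outside $Q$.
\end{lemma}

\begin{proof}
Call a compact set \emph{good} if some diffeomorphism isotopic to the identity takes $Z$ to a field tangent to $\xi$ near that set. Compact subsets of good sets are good, every good set has a good neighbourhood, and contact isotopies take good sets to good sets.\\

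\textbf{Step I (the graph $\Lambda=G\times\{\frac12\}$ is good).} Let $V$ be the lift of $\partial_x+\partial_y$ to $\xi$ over $\Sigma_0$. It is nowhere tangent to the two circles of $\Lambda$. We first enclose $\Lambda$ in a flow box of $V$.

Near the vertex, $\theta'=dt+\frac\kappa2(x\,dy-y\,dx)$. In the coordinates
\[
p=x-y,\qquad q=t-\tfrac12+\tfrac\kappa4(x^2-y^2),\qquad w=\tfrac12(x+y)
\]
we have $V=\partial_w$, and the two circles are the curves $\tau\mapsto(\pm\tau,\pm\frac\kappa4\tau^2,\frac\tau2)$. The four half-edges leave a small cube $\{|p|,|q|,|w|\leq\delta\}$ through the faces $|p|=\delta$, at points with four distinct values of $(p,q)$. Choose in this cube a graph over the $(p,q)$-square which contains the half-edges near their exit points. Attach to it two thin bands, transverse to $V$, along the remaining parts of the two circles. We get a compact connected surface $S$, with nonempty boundary, transverse to $V$. Flow $S$ forwards and backwards, for short times along the bands and for longer times inside the cube. This gives an embedding $S\times[-1,1]\to N$ which maps the intervals into orbits of $V$ and contains $\Lambda$ in the interior of its image.

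The surface $S$ retracts to a graph, and $S^2$ is simply connected. So along $S$ the cooriented plane field $TS$ is homotopic to a field transverse to $Z$. Apply Theorem \ref{thm:directed} to a slightly larger open surface. With the isotopy extension theorem, it gives an ambient isotopy which makes $S$ transverse to $Z$. The moved flow box and a thin flow box of $\pm Z$ are two tubular neighbourhoods of the moved surface. A further ambient isotopy takes the first to the second, interval by interval. The inverse of the resulting diffeomorphism takes $Z$ to a multiple of $V$ near $\Lambda$.\\

\textbf{Step II (the page $P$ is good).} Extend $P$ slightly beyond its boundary, and let $H$ be a function on $N$ which vanishes transversally along the extended surface. The contact vector field $X_H$ is tangent to this surface and to $\xi$ along it, and vanishes there only where the two planes coincide. Near the interior of $P$ write $H=f\cdot(t-\frac12)$, and choose the sign of $H$ so that $f<0$ on the interior of $P$. The Hamiltonian $t-\frac12$ generates $\nu+(t-\frac12)\partial_t$, so $X_H=f\nu$ on the interior of $P$. Along $\partial P$ the field $X_H$ is nonzero and transverse to $\partial P$, and by continuity it points inwards. Therefore its flow moves $P$ into any given neighbourhood of $\Lambda$. By Step I, $P$ is good.\\

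\textbf{Step III.} Choose an open set $U\supset P$ with good closure. By Lemma \ref{lem:squeeze}, a contact isotopy moves $N\setminus U$ into $Q$. The image of $\overline U$ is good and contains $N\setminus Q$.
\end{proof}

To finish the proof of Theorem \ref{thm:vertical} (b), let $\Psi_r$ be the lift of $\chi_s\circ\Phi$, where $r=e^s$. The map $\Phi$ does not depend on $r$, so the bounds on $D\Psi_r^{\pm1}$ follow from Lemma \ref{lem:squeeze}. Outside $\Phi^{-1}(Q)$ the vector $D\Phi\,Z$ lies in $\xi$, and so does its image under the contactomorphism $\chi_s$. On $\Phi^{-1}(Q)$ we have $\theta'(D\Psi_r\,Z)=r^{-1}\theta'(D\Phi\,Z)$. Since $\theta'$ is a fixed nonvanishing multiple of $\theta$, we get $|\theta(D\Psi_r\,Z)|\leq C/r$ everywhere. \qed

\section{Counterexamples to Gromov's conjecture}

For $r\geq1$ we use the left-invariant norm
\[
\|w\|_r=\max\{|w_h|,\ |\theta(w)|/r\}.
\]
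The letter $C$ denotes constants which do not depend on $r$.

\subsection{The first Heisenberg group}

We prove Theorem \ref{thm:H1}. Fix $0<\varepsilon<1$, take $\Psi_r$ from Theorem \ref{thm:vertical} (b), and put
\[
T=\delta_{r^2}\circ\Psi_r .
\]
This map is at bounded distance from $\delta_{r^2}$. It satisfies $|DT\,w|\geq C^{-1}r^{1-\varepsilon}|w|$, so conditions 1. and 2. of Lemma \ref{lem:limit} hold for large $r$, with $R=r^2$.

Let $\|w\|_r\leq1$, that is, $|w_h|\leq1$ and $|\theta(w)|\leq r$. Then
\[
|D\Psi_r\,w|\leq Cr^{1+\varepsilon},\qquad
|\theta(D\Psi_r\,w)|\leq|D\Psi_r\,w_h|+r\,|\theta(D\Psi_r\,Z)|\leq Cr^{\varepsilon}.
\]
The dilation multiplies the horizontal part by $r^2$ and the vertical part by $r^4$. Hence $\|DT\,w\|_r\leq Cr^{3+\varepsilon}$. Lemma \ref{lem:limit} gives a homeomorphism with exponent
\[
\frac{2\log r}{(3+\varepsilon)\log r+\log C}.
\]
This is arbitrarily close to $\frac23$ if we first take $\varepsilon$ small and then $r$ large. The inequality $\alpha(\HH^1)\leq\frac23$ is \eqref{eq:gromov}. \qed

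\subsection{Higher dimensions}

We prove Theorem \ref{thm:Hn}. Let $m=\max\{1,n-2\}$, so that $\frac{m+1}{m+2}=\max\{\frac23,\frac{n-1}n\}$. For each $r\geq1$ we construct bounded diffeomorphisms $\Psi_1,\ldots,\Psi_m$ and horizontal subbundles $E_0=0,E_1,\ldots,E_m$ such that
\begin{enumerate}[label=($\mathcal I$\arabic*)]
\item $\|D\Psi_j^{\pm1}\|\leq C$,
\item $D(\delta_r\circ\Psi_j)$ maps $E_{j-1}\oplus\R Z$ onto $E_j$.
\end{enumerate}

For $n=2$, take $\Psi_1$ from Theorem \ref{thm:vertical} (a). For $n\geq3$, suppose that $E_{j-1}$ is spanned by a horizontal graphical frame whose bounds do not depend on $r$. Since $j\leq n-2$, Proposition \ref{prop:frames} gives $\Psi_j$ and a horizontal graphical frame $W_1,\ldots,W_j$, again with bounds independent of $r$. Let $E_j$ be spanned by the fields $r^{-1}(\delta_r)_*W_i$. Their coefficients are those of the $W_i$ composed with $\delta_r^{-1}$, and this composition does not increase any bounds. So the induction continues.\\

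Put $S_j=\delta_r\circ\Psi_j$ and $T=\delta_r\circ S_m\circ\cdots\circ S_1$. This map is at bounded distance from $\delta_R$, where $R=r^{m+1}$. By ($\mathcal I$1) we have $|DT\,w|\geq C^{-1}r^{m+1}|w|$. Thus conditions 1. and 2. of Lemma \ref{lem:limit} hold for large $r$.

Let $\|w\|_r\leq1$. We claim that for $0\leq j\leq m$ the vector $D(S_j\circ\cdots\circ S_1)\,w$ can be written as $p_j+q_j$, where
\[
p_j\in E_j\oplus\R Z,\quad|p_j|\leq Cr^{j+1},\qquad q_j\in\xi,\quad|q_j|\leq Cr^j .
\]
For $j=0$ take $p_0=\theta(w)Z$ and $q_0=w_h$. Suppose that the claim holds for some $j<m$. By ($\mathcal I$2) the vector $D\Psi_{j+1}\,p_j$ is horizontal, so the dilation multiplies it only by $r$. Hence $DS_{j+1}\,p_j$ lies in $E_{j+1}$ and has length at most $Cr^{j+2}$. The vector $DS_{j+1}\,q_j$ has horizontal part of length at most $Cr^{j+1}$, which we take as $q_{j+1}$. Its vertical part has length at most $Cr^{j+2}$, and we add it to $DS_{j+1}\,p_j$ to form $p_{j+1}$. This proves the claim.

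In particular $|p_m+q_m|\leq Cr^{m+1}$. After the last dilation, the horizontal part has length at most $Cr^{m+2}$ and the vertical part at most $Cr^{m+3}$. So $\|DT\,w\|_r\leq Cr^{m+2}$, and Lemma \ref{lem:limit} gives a homeomorphism with exponent
\[
\frac{(m+1)\log r}{(m+2)\log r+\log C}.
\]
This tends to $\frac{m+1}{m+2}$ as $r\to\infty$. \qed

\appendix
\section{Appendix}

\begin{lemma}
There are smooth functions $\varphi_1,\varphi_2:N\to\R$ such that $(Z\varphi_1,Z\varphi_2)$ never vanishes.
\end{lemma}

\begin{proof}
Cover $T^{2n}$ by finitely many open sets over which $N$ is trivial, with fibre coordinates $t_1,\ldots,t_l\in\R/\Z$. Let $\eta_1,\ldots,\eta_l$ be a subordinate partition of unity. On every fibre, the function $\sum_j\eta_j\cos(2\pi jt_j)$ is a nonconstant trigonometric polynomial. By compactness, a large multiple $\omega$ of it has oscillation greater than $2\pi$ on every fibre. So $e=(\cos\omega,\sin\omega)$ maps every fibre onto the unit circle.

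For each fibre, consider the function $\mu\mapsto\int\exp\langle\mu,e\rangle\,dz$ on $\R^2$, where the integral is over that fibre. It is proper and has positive definite Hessian. Its unique minimum point $\mu$ therefore depends smoothly on the fibre. The equation for this minimum says that the nowhere vanishing map $\exp\langle\mu,e\rangle\,e:N\to\R^2$ has mean zero on every fibre. Let $(\varphi_1,\varphi_2)$ be its primitive along the fibres, normalized to have mean zero.
\end{proof}

\end{document}
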